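\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{rmk}{Remark}
\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\numberwithin{equation}{section}
\newtheorem{ourtheorem}{Theorem}
\newtheorem{ourcorollary}[ourtheorem]{Corollary}
\newtheorem{ourconjecture}[ourtheorem]{Conjecture}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HFh}{\widehat{\mathrm{HF}}}
\newcommand{\CFh}{\widehat{\mathrm{CF}}}
\newcommand{\Kht}{\widetilde{\mathrm{Kh}}}
\newcommand{\Szt}{\widetilde{\mathrm{Sz}}}
\newcommand{\dsz}{d_{\mathrm{Sz}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
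\newcommand{\x}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{Szab\'o's differential and the unoriented skein cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By iterating an unoriented skein exact triangle, Ozsv\'ath and Szab\'o obtained a spectral sequence from the reduced Khovanov homology of a link to the Heegaard Floer homology of its branched double cover. Its higher differentials count holomorphic polygons. Szab\'o later defined a differential by counting planar configurations, and it is conjectured to give the same result. We prove that, up to filtered homotopy equivalence, the Ozsv\'ath--Szab\'o differential equals Szab\'o's plus terms that lower the $\delta$-grading by at least three. This proves one inequality in the conjecture for all links, and the whole conjecture for links of reduced Khovanov width at most three. We also show that Szab\'o homology is computed by an explicit spanning tree complex.
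\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

\emph{Heegaard Floer homology} \cite{OS1} is defined by counting holomorphic disks, while \emph{Khovanov homology} \cite{Kh} is read off from the planar resolutions of a link diagram. The two are joined by the unoriented skein relation. Ozsv\'ath and Szab\'o \cite{bdc} iterate the skein exact triangle for branched double covers over all crossings of a diagram $D$ of a link $L$. The result is a complex $X(D)$, filtered by the cube of resolutions, that computes $\HFh(-\Sigma(L))$. The $E^2$ page of its spectral sequence is the reduced Khovanov homology $\Kht(L)$. Throughout, coefficients are in $\F$ unless stated otherwise.

Much of the subsequent work asks what the maps in such a construction are. For knot Floer homology, Manolescu's triangle \cite{Man} is made combinatorial by Wong \cite{Wong}, and is made local and $\delta$-graded by Petkova and Wong \cite{PW}. It is iterated in \cite{BL, BLS}, and spectral sequences starting at Khovanov homology are obtained by Dowlin \cite{Dow} and Nahm \cite{Nahm}. When a triangle is iterated, the maps along the edges of the cube can be identified. The difficulty lies in the maps along the diagonals, which count polygons with arbitrarily many sides. For $X(D)$, Lipshitz, Ozsv\'ath, and Thurston \cite{LOT} give an algorithm based on bordered Floer homology, but it does not express these maps in terms of the resolutions of $D$.

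Szab\'o \cite{Sz} proposes such an expression. He defines a differential $\dsz$ on the reduced Khovanov chain group, whose diagonal components are given by five families of configurations of circles and arcs in the sphere. It lowers the $\delta$-grading by exactly one, and its homology $\Szt(L)$ is an invariant of the pointed link $L$. The following conjecture is supported by the computations of Seed \cite{Seed}.

\begin{ourconjecture}[\cite{Sz, Seed}]
  \label{conj:sz}
  For any link $L \subset S^3$,
  \begin{enumerate}[label=(\alph*)]
    \item $\rk \Szt(L) = \rk \HFh(-\Sigma(L))$; and
    \item the spectral sequences of Szab\'o and of Ozsv\'ath and Szab\'o are isomorphic from the $E^2$ page on.
  \end{enumerate}
\end{ourconjecture}

In this paper, we show that Szab\'o's formulas give the leading term of the polygon counts, on faces of every dimension.

\begin{ourtheorem}
  \label{thm:main}
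  Let $D$ be a connected, pointed, decorated link diagram. Then $X(D)$ is homotopy equivalent, as a complex filtered by the cube, to the reduced Khovanov chain group of $D$ with a differential of the form
  \[
    \dsz + d^{(3)} + d^{(5)} + \dotsb,
  \]
  where $d^{(j)}$ lowers the $\delta$-grading by $j$.
\end{ourtheorem}

Filtering by $\delta$ instead of by the cube, we obtain one half of Conjecture~\ref{conj:sz}(a).

\begin{ourcorollary}
  \label{cor:ss}
  For any link $L$, there is a spectral sequence from $\Szt(L)$ to $\HFh(-\Sigma(L))$ whose successive differentials lower $\delta$ by $3, 5, 7, \dotsc$. In particular,
  \[
    \rk \Szt(L) \geq \rk \HFh(-\Sigma(L)),
  \]
  with equality if $\Szt(L)$ is supported in three consecutive $\delta$-gradings.
\end{ourcorollary}

\begin{ourcorollary}
  \label{cor:width}
  If $\Kht(L)$ is supported in three consecutive $\delta$-gradings, then both parts of Conjecture~\ref{conj:sz} hold for $L$. In particular, they hold for all links of Turaev genus at most two.
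\end{ourcorollary}

The last class contains all Montesinos links and all almost alternating links \cite{AK}. For the links in Corollary~\ref{cor:width}, every page of the Ozsv\'ath--Szab\'o spectral sequence can therefore be bigraded so that $d^r$ has $(h, q)$-degree $(r, 2r-2)$. The existence of such gradings is considered by Baldwin \cite{Bal} and Greene \cite{Gre}.

\begin{rmk}
  We do not prove that the spectral sequence in Corollary~\ref{cor:ss} always collapses. For links of larger width, the reverse inequality in Conjecture~\ref{conj:sz}(a) remains open.
\end{rmk}

Our second result is a smaller complex for Szab\'o homology, valid for all links. Let $\KK$ be the field of rational functions over $\F$ with one variable $z_c$ for each crossing $c$ of $D$. Give every edge of $D$ the weight $1$. Then, at each crossing $c$, multiply the weight of one edge of the upper strand by $z_c$, and the weight of the other by $z_c^{-1}$. Let $T(D)$ be the $\KK$-vector space spanned by the connected resolutions $v \in \{0,1\}^n$, which correspond to the spanning trees of a Tait graph. Grade it by $\delta(v) = -|v|/2$.

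Suppose that $v < w$ are connected resolutions with $|w| = |v| + 2$. If we leave unresolved the two crossings where they differ, we see one circle lying over another. The crossings cut these circles into four segments. Let $s_1, s_3$ be the products of the weights on the upper segments and $s_2, s_4$ those on the lower segments, and define
\begin{equation}
  \label{eq:tree}
  \langle \partial v, w \rangle = \frac{1 + AB}{(1+A)(1+B)}, \qquad A = s_1 s_2, \quad B = s_2 s_3.
\end{equation}

\begin{ourtheorem}
  \label{thm:tree}
  For any connected diagram $D$ of a link $L$, the pair $(T(D), \partial)$ is a complex, and its homology is isomorphic to $\Szt(L) \otimes \KK$, up to an overall shift in $\delta$.
\end{ourtheorem}

\begin{rmk}
  For links of nonzero determinant, a differential of the shape \eqref{eq:tree} was found in the twisted Floer cube by Baldwin, Ozsv\'ath, and Szab\'o, in unpublished work. Kriz and Kriz \cite{KK} prove that its homology is a link invariant. What is new in Theorem~\ref{thm:tree} is the relation with Szab\'o's complex. The idea of twisting a cube of resolutions comes from that work, and from \cite{BL, Rob}. The idea of sliding weights through a crossing, used in Section~\ref{sec:tree}, is due to Jaeger \cite{Jae} in the case of Khovanov homology.
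\end{rmk}

The proof of Theorem~\ref{thm:main} involves no new polygon counts. We lift both complexes to a Laurent polynomial ring, with a variable for each edge of $D$. In contrast with the papers just cited, we do not pass to the field of fractions. The complex at each vertex becomes a Koszul resolution, and the Ext groups between two vertices vanish in a range that grows with the topology of the saddle cobordism between them. As a result, the leading term of the cube is determined by its edges and by a single kind of square. These are in turn determined by the twisted Floer homology of unlinks.

\subsection*{Organization}

Section~\ref{sec:background} fixes our algebraic conventions and recalls Szab\'o's complex. We construct the two twisted cubes in Section~\ref{sec:cubes}. In Section~\ref{sec:grading}, we prove the vanishing result and use it to put a $\delta$-filtration on the Floer cube. Theorem~\ref{thm:main} and its corollaries are proven in Section~\ref{sec:proof}, and Theorem~\ref{thm:tree} in Section~\ref{sec:tree}.

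\section{Background}
\label{sec:background}

\subsection{Algebraic structures}

Let $R$ be a Laurent polynomial ring over $\F$. Its units are exactly the monomials. A \emph{complex} is a finitely generated free $R$-module with a differential; no grading is assumed.

A \emph{cube} is a complex $\cC = \bigoplus_{v \in \{0,1\}^n} C_v$ whose differential has components $d_{vw} \colon C_v \to C_w$ only for $v \leq w$. Maps and homotopies of cubes must satisfy the same condition. For a face $f = [v, w]$, we write $\cC_f$ for the subquotient complex $\bigoplus_{v \leq u \leq w} C_u$. A homotopy equivalence of cubes restricts to one on every face. We call $|v| = \sum v_i$ the \emph{height} of $v$, and call $2$-dimensional faces \emph{squares}. The following facts are standard.

\begin{lem}
  \label{lem:alg}
  Let $\cC$ be a cube.
  \begin{enumerate}
    \item If each $(C_v, d_{vv})$ is homotopy equivalent to a complex $K_v$, then $\cC$ is homotopy equivalent to a cube whose vertex complexes are the $K_v$.
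    \item A map of cubes that is a quasi-isomorphism at every vertex is a homotopy equivalence of cubes.
    \item For $v < w$ and $h \colon C_v \to C_w$, conjugating the differential by $\Id + h$ adds $d_{ww} h + h d_{vv}$ to $d_{vw}$. The only other components that change belong to faces strictly containing $[v, w]$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Homotopy equivalent complexes become isomorphic after adding contractible summands, and contractible summands at the vertices of a cube can be canceled. This gives (1). The cycles $Z$ of an acyclic complex $P$ fit into an exact sequence $0 \to Z \to P \to Z \to 0$. Since $R$ has finite global dimension, $Z$ is projective, and so $P$ is contractible. Applying (1) to a mapping cone now gives (2). Finally, (3) is the identity $(\Id + h) d (\Id + h) = d + dh + hd$.
\end{proof}

\subsection{Resolutions and Szab\'o's complex}
\label{ssec:sz}

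Fix a connected diagram $D \subset S^2$ with $n \geq 1$ crossings, a checkerboard coloring, and a basepoint on an edge $e_0$. Let $E$ be the set of edges. For $v \in \{0,1\}^n$, let $D_v$ be the corresponding resolution, and let $c_v$ be its number of circles. For a face $f$, let $D_f$ be the diagram in which only the crossings that are constant on $f$ are resolved.

The reduced Khovanov chain group $V_v$ is spanned by the labelings of the circles of $D_v$ by $1$ and $x$ in which the pointed circle is labeled $x$. Up to an overall shift, which we ignore, the $\delta$-grading $q/2 - h$ is
\[
  \delta = \tfrac{1}{2} (c_v - |v|) - \#\{\text{circles labeled } x\}.
\]
We say that a map has \emph{drop $s$} if it lowers $\delta$ by $s$, and write $g^{(s)}$ for the part of drop $s$ of a map $g$. Let $\x_v$ be the generator with all circles labeled $x$, and $\one_v$ the one with all unpointed circles labeled $1$.

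Each crossing that changes along a face $[v, w]$ is recorded by an arc with endpoints on $D_v$. A \emph{decoration} of $D$ is a choice of orientation for each of these arcs. Circles that meet no arc are \emph{passive}; the other circles and the arcs form the \emph{active part}. A \emph{leaf} is a circle of $D_v$ containing exactly one endpoint of an arc.

A square $f$ is \emph{toral} if its two arcs have interleaved endpoints on a single circle. The endpoints then cut this circle into four segments. The diagram $D_f$ consists of the passive circles, together with one circle lying over another as in a Reidemeister~II move. Each of these two is the union of a pair of opposite segments.

For any $v, w \in \{0,1\}^n$, let $k$ be the number of crossings where they differ. Let $\Gamma_{vw}$ be the planar graph obtained by flattening these crossings to $4$-valent vertices and resolving the others, and let $m$ be its number of components. If $f = [v,w]$ is a face, we also write $\Gamma_f$. Define
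\[
  \kappa(v, w) = \tfrac{1}{2} (k + c_v + c_w) - m.
\]

\begin{lem}
  \label{lem:kappa}
  We have $\kappa(v, v) = 0$, and $\kappa(v, w) \geq 1$ if $v \neq w$. If $v < w$, then $\kappa(v, w) = 1$ exactly when $[v, w]$ is a $1$-face or a toral square.
\end{lem}

\begin{proof}
  The saddle cobordism from $D_v$ to $D_w$ is orientable, has $m$ components, and has Euler characteristic $-k$. A component of genus $g$ with $b \geq 2$ boundary circles therefore contributes $g + b - 2$ to $\kappa$. This is $0$ for an annulus, is $1$ for $(g, b) = (0, 3)$ or $(1, 2)$, and is larger otherwise.
\end{proof}

Szab\'o \cite{Sz} assigns a map of drop $1$ to every face of positive dimension, and proves that the sum $\dsz$ of these maps squares to zero for every decorated diagram. We need only the following parts of his definition.
\begin{enumerate}[label=(S\arabic*)]
  \item \label{S1} The map is the identity on passive circles, and otherwise depends only on the active part, up to orientation-preserving diffeomorphism of $S^2$. It vanishes if the active part is disconnected. On a $1$-face, it is Khovanov's merge or split map.
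  \item \label{S2} If a point of $D$ lies on a circle labeled $x$ in a generator, then it does so in every term of the image.
  \item \label{S3} Suppose there are at least two arcs and at least one leaf. If the map is nonzero, then the configuration is of Szab\'o's type~E. In this case, exactly one active circle of $D_v$ is not a leaf, and the map vanishes unless this circle is labeled $1$ and all leaves are labeled $x$.
  \item \label{S4} Suppose further that every arc joins one central circle to a leaf. The generator just described is sent to $x$ if the arcs are pairwise \emph{compatible}, meaning that each pair is of type~E, and to $0$ otherwise. Two arcs on the same side of the central circle that both point towards it are compatible. Reversing one arc of a pair changes whether the pair is compatible.
  \item \label{S5} For a toral square, the map is either the identity or zero, and reversing one arc exchanges the two cases.
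\end{enumerate}

\section{The twisted cubes}
\label{sec:cubes}

From now on, let
\[
  R = \F[t_e^{\pm 1} \mid e \in E] \Big/ \Big(1 + \prod_{e \in E} t_e\Big),
\]
which is the Laurent polynomial ring on the $t_e$ with $e \neq e_0$. For $\phi \in \Z^E$, write $t^\phi = \prod t_e^{\phi(e)}$. We identify a circle $C$ of a resolution with the indicator function of its edges, and write $t_C$ for the corresponding monomial.

Let $x_C$ be the operator that changes the label of $C$ from $1$ to $x$, and vanishes if that label is already $x$. Define
\[
  K_v = \Big(V_v \otimes R, \ \sum_{C \text{ unpointed}} (1 + t_C) \, x_C\Big).
\]
The monomials $t_C$ here are part of a system of coordinates for $R$. Thus $K_v$ is a Koszul resolution of
\[
  O_v = R / (1 + t_C \mid C \subset D_v),
\]
and its homology is generated by $\x_v$. Let $O_{vw}$ be the quotient of $R$ by the relations of both $O_v$ and $O_w$. A \emph{Koszul cube} is a cube whose vertex complexes are the $K_v$.

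We attach two kinds of coefficients to a Koszul cube. For a $1$-face $[v, w]$ and a chain map $g \colon K_v \to K_w$, define $\epsilon(g) \in O_{vw}$ to be the coefficient of $\x_w$ in $g(\x_v)$ if the face is a split, and the coefficient of $\one_w$ in $g(\one_v)$ if it is a merge.

Next, let $f = [v, w]$ be a toral square, with middle vertices $u$ and $u'$. Then $O_v = O_w$, and we call this ring $O$. Let $s_1, \dotsc, s_4 \in O$ be the monomials of the four segments in cyclic order, with $s_1$ and $s_3$ on the upper circle of $D_f$, so that $s_1 s_2 s_3 s_4 = 1$. Set $A = s_1 s_2$ and $B = s_2 s_3$. These are part of a system of coordinates for $O$. We name $u$ and $u'$ so that their active circles have monomials $A^{\pm 1}$ and $B^{\pm 1}$ respectively.

Choose unpointed active circles $C \subset D_u$ and $C' \subset D_{u'}$, and invert $1 + t_C$ and $1 + t_{C'}$. This turns $O$ into $O' = O[(1+A)^{-1}, (1+B)^{-1}]$. Now $K_u$ has the contraction $h_u$ that changes the label of $C$ from $x$ to $1$ and divides by $1 + t_C$, and similarly for $K_{u'}$. After canceling these two vertices, $\cC_f$ becomes the mapping cone of
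\begin{equation}
  \label{eq:zigzag}
  d_{vw} + d_{uw} h_u d_{vu} + d_{u'w} h_{u'} d_{vu'} \colon K_v \to K_w.
\end{equation}
On homology, this map is multiplication by an element $\rho_f(\cC) \in O'$.

\subsection{The Szab\'o cube}

For $I \subset E \setminus \{e_0\}$, add a curl to $D$ on each edge in $I$. Do so in such a way that the $0$-resolution of the curl has a small circle on the black side of the edge, and orient its arc towards the edge. For $v \leq w$, define $(d_I)_{vw} \colon V_v \to V_w$ by labeling all the small circles $x$, and applying Szab\'o's map for the face that goes from $v$ to $w$ and changes every curl from $0$ to $1$. Thus $d_\emptyset = \dsz$. Define
\[
  d^{\cS} = \sum_I \prod_{e \in I} (1 + t_e) \, d_I, \qquad \cS = \Big(\bigoplus_v V_v \otimes R, \ d^{\cS}\Big).
\]

\begin{lem}
  \label{lem:sz-cube}
  $\cS$ is a Koszul cube. Its differential has drop $1$, and specializes to $\dsz$ when all $t_e$ are set to $1$.
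\end{lem}

\begin{proof}
  A small circle labeled $x$ contributes $-1/2$ to $\delta$, and so does a curl with its $1$-resolution. Hence each $d_I$ has drop $1$.

  Apply the relation $\dsz^2 = 0$ to the diagram with curls on $I$. Since small circles keep their labels while they are passive, we get
  \[
    \sum_{J \sqcup J' = I} d_J \, d_{J'} = 0.
  \]
  Now let $e \in J$. By \ref{S2}, the edge $e$ lies on a circle labeled $x$ in every term of the image of $d_J$. By \ref{S1} and \ref{S3}, $d_J$ vanishes on generators in which $e$ lies on a circle labeled $x$. Therefore $d_J d_{J'} = 0$ whenever $J \cap J' \neq \emptyset$. Together, the two identities give $(d^{\cS})^2 = 0$.

  By \ref{S1} and \ref{S4}, for $I \neq \emptyset$ the map $(d_I)_{vv}$ is $x_C$ if $I$ lies on a single unpointed circle $C$, and is zero otherwise. Since $\sum_{I \subset C} \prod_{e \in I} (1 + t_e) = t_C$, the vertex complex is $K_v$.
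\end{proof}

\begin{lem}
  \label{lem:sz-coeff}
  We have $\epsilon(d^{\cS}_{vw}) = 1$ for every $1$-face. Possibly after exchanging the words ``upper'' and ``lower'' once and for all, every toral square $f$ satisfies
  \begin{equation}
    \label{eq:rho}
    \rho_f(\cS) = \frac{1 + AB}{(1+A)(1+B)}.
  \end{equation}
  The last two terms of \eqref{eq:zigzag} contribute $p / (1+A)$ and $q / (1+B)$ to $\rho_f(\cS)$, where $p \in \{1, A\}$ and $q \in \{1, B\}$.
\end{lem}

\begin{proof}
  No curl contributes to the image of $\x_v$, so a split sends $\x_v$ to $\x_w$.

  Consider a merge of circles $C$ and $C'$. Say that its arc \emph{favors} $C$ if it is compatible with the arc of a curl on $C$. There is an orientation-preserving diffeomorphism of the sphere that exchanges $C$ and $C'$, matches their black sides, and reverses the arc. So by \ref{S1} and \ref{S4}, the arc favors exactly one of the two circles, and reversing it changes which one. Suppose $C$ is unpointed and labeled $1$, and $C'$ is labeled $x$. Only curls on $C$ can contribute. Summing over them, we see that the merged circle is labeled $x$, with coefficient $t_C$ if the arc favors $C$ and coefficient $1$ otherwise. If both circles are labeled $1$, no curl contributes to the term labeled $1$, by \ref{S2}. Since $t_C = 1$ in $O_{vw}$, we get $\epsilon = 1$ whether or not $C'$ is pointed.

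  Now let $f$ be toral. Let $A_* \in \{A^{\pm 1}\}$ and $B_* \in \{B^{\pm 1}\}$ be the monomials of the circles of $D_u$ and $D_{u'}$ favored by the merging arcs. Evaluate \eqref{eq:zigzag} on $\x_v$. Using the formulas above and the identity $1/(1+A) = A^{-1}/(1 + A^{-1})$, we obtain
  \[
    \rho_f(\cS) = \sigma + \frac{A_*}{1 + A_*} + \frac{B_*}{1 + B_*},
  \]
  where $\sigma \in \F$ is given by \ref{S5}. Reversing an arc changes $\sigma$ by $1$. It also inverts one of $A_*$ and $B_*$, which changes the corresponding fraction by $1$. Hence $\rho_f(\cS)$ does not depend on the decoration.

  The displayed expression equals either \eqref{eq:rho} or $(A+B) / ((1+A)(1+B))$, and the latter is \eqref{eq:rho} with the upper and lower circles exchanged. The active parts of any two toral squares are related by an orientation-preserving diffeomorphism that matches black sides. Such a diffeomorphism takes the upper circle to the upper circle. By \ref{S1}, the same alternative holds for all toral squares.
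\end{proof}

Which alternative occurs depends on a chirality convention in \cite{Sz}, and it does not matter. We write as though no exchange is needed. In the other case, ``upper'' and ``lower'', as well as ``above'' and ``below'', are to be exchanged in all that follows. We return to this point in the proof of Theorem~\ref{thm:tree}.

\subsection{The Floer cube}

A \emph{Fox coloring} of $D_f$ is a function $\phi \colon E \to \Z$ with the following properties. It takes equal values on two edges joined at a resolved crossing. At an unresolved crossing, it takes a single value $a$ on the upper strand, and its two values on the lower strand add up to $2a$. Choose a basis $\phi_1, \dotsc, \phi_l$ for the Fox colorings modulo constants, and let $K(D_f)$ be the Koszul complex over $R$ on the elements $1 + t^{\phi_i}$. There are three cases of interest.
\begin{itemize}
  \item For a vertex, $K(D_v) = K_v$.
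  \item For a $1$-face, Fox colorings are constant on the active component. So $K(D_f) = K_v$, where $v$ is the endpoint with fewer circles.
  \item For a toral square $[v, w]$, the Fox colorings are spanned by the circles of $D_v$ and the difference of the two lower segments. Since $s_2 s_4^{-1} = AB$, the complex $K(D_f)$ resolves $O / (1 + AB)$.
\end{itemize}

\begin{defn}
  A \emph{skein cube} for $D$ is a cube $\cC$ over $R$ such that $\cC_f \simeq K(D_f)$ whenever $f$ is a vertex, a $1$-face, or a toral square.
\end{defn}

We recall the construction of $X(D)$ from \cite[Sections 4 and 6]{bdc}. Remove a small ball around each crossing, and let $M$ be the double cover of what remains, branched over the remaining part of $L$. For $v \in \{0, 1, \infty\}^n$, where $\infty$ stands for an unresolved crossing, $\Sigma(D_v)$ is a Dehn filling of $M$. There is a weakly admissible, pointed Heegaard multi-diagram $(S, \boldsymbol{\alpha}, \{\boldsymbol{\eta}(v)\})$ in which $(S, \boldsymbol{\alpha}, \boldsymbol{\eta}(v))$ represents $-\Sigma(D_v)$. Up to small isotopy, $\boldsymbol{\eta}(v)$ consists of one curve for each crossing $c$, depending only on $v_c$, and of further curves that do not depend on $v$. Then
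\[
  X(D) = \bigoplus_{v \in \{0,1\}^n} \CFh(\boldsymbol{\alpha}, \boldsymbol{\eta}(v)).
\]
The differential counts holomorphic polygons with one side on $\boldsymbol{\alpha}$, whose other corners are canonical generators $\Theta$ between consecutive $\boldsymbol{\eta}$'s.

Let $\mu_e$ be the Wirtinger meridian of the edge $e$, based at a point above the diagram. Let $\gamma_e \subset M$ be the lift of $\mu_e \mu_{e_0}^{-1}$ starting at a fixed preimage of that point. Represent the class of $\gamma_e$ by a generic $1$-cycle on $S$, with $\gamma_{e_0} = 0$. Define $\cX$ in the same way as $X(D)$, but over $R$, by counting a polygon $\psi$ with the weight
\[
  \prod_{e \in E} t_e^{\, \partial_{\boldsymbol{\alpha}} \psi \cdot \gamma_e}.
\]
For a crossing $c$, define the $(n-1)$-dimensional cube $\cX^c$ likewise, with $v_c$ fixed to be $\infty$.

\begin{prop}
  \label{prop:floer}
  $\cX$ is a $\Z/2$-graded skein cube that specializes to $X(D)$ when all $t_e$ are set to $1$. For each crossing $c$, it is homotopy equivalent to $\cX^c$, as a cube in the other $n - 1$ directions.
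\end{prop}

\begin{proof}
  The weights form a rank one local system on the torus $\mathbb{T}_{\boldsymbol{\alpha}}$. They are multiplicative under juxtaposition, so the associativity relations continue to hold. Polygons with no side on $\boldsymbol{\alpha}$ carry no weight.

  The proof of \cite[Theorem~4.1]{bdc} has three ingredients: the associativity relations, counts of polygons among the $\boldsymbol{\eta}$'s alone, and the fact that the triangle map associated to a small isotopy is a quasi-isomorphism. The last fact also holds with twisted coefficients \cite[Section~8]{OS2}, so the proof applies unchanged. It shows that $\cX$ is a complex. It also shows that the polygon counts along a direction $c$ give a quasi-isomorphism from the cone of $\{v_c = 0\} \to \{v_c = 1\}$ to $\{v_c = \infty\}$, for each value of the other coordinates, and that these assemble into a map of cubes in the other directions. By Lemma~\ref{lem:alg}(2), we get $\cX \simeq \cX^c$. Applying the same argument to one direction of a face at a time gives $\cX_f \simeq \CFh(-\Sigma(D_f); R)$.

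  Here, a class $\phi \in H^1(\Sigma(D_f); \Z)$ acts on $R$ by $\prod t_e^{\phi(\gamma_e)}$. By the Wirtinger presentation, the assignment $\phi \mapsto (e \mapsto \phi(\gamma_e))$ identifies $H^1(\Sigma(D_f); \Z)$ with the Fox colorings of $D_f$ that vanish on $e_0$. If $D_f$ is a diagram of an unlink, then $\Sigma(D_f)$ is a connected sum of copies of $S^1 \times S^2$. We may compute its twisted complex from the standard diagram \cite[Section~8]{OS2}. Each summand contributes two generators and two bigons, and the result is $K(D_f)$. Thus $\cX$ is a skein cube.

  Finally, orient isotopic curves in the same way, and so that the $0$-curve of each crossing meets its $1$-curve positively. All the generators $\Theta$ that occur in $\cX$ then have the same intersection sign. Hence intersection signs, adjusted if necessary by the parity of $|v|$, give a $\Z/2$-grading in which the differential is odd.
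\end{proof}

\section{Gradings}
\label{sec:grading}

The definition of a skein cube does not mention $\delta$. In this section, we show that every skein cube nevertheless carries a $\delta$-filtration. The reason is the following vanishing result.

\begin{lem}
  \label{lem:ext}
  Let $v, w \in \{0,1\}^n$, and let $r$ be the number of crossings $c$ with $v_c > w_c$. Then $O_{vw}$ is a Laurent polynomial ring, and the homology of $\Hom_R(K_v, K_w)$ is a free $O_{vw}$-module that vanishes in drops less than $\kappa(v, w) - r$.
\end{lem}

\begin{proof}
  Form the bipartite graph whose vertices are the circles of $D_v$ and of $D_w$, in which each $e \in E$ joins the two circles containing it. Its components correspond to the $m$ components of $\Gamma_{vw}$. In each component, choose one circle of $D_v$ as a root, taking the pointed circle when there is one. A spanning forest gives a minor of the incidence matrix equal to $\pm 1$. So the circles of $D_w$, together with the $c_v - m$ non-root circles of $D_v$, are part of a basis of $\Z^E$. Each root is an integer combination of the other circles in its component. This proves the first claim.

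  Since $K_v$ and $K_w$ are free resolutions, the homology in question is $\operatorname{Ext}_R^*(O_v, O_w)$. This is the Koszul cohomology of the elements $1 + t_C$ acting on $O_w$, where $C$ runs over the unpointed circles of $D_v$. The non-root circles give a regular sequence of length $c_v - m$, with quotient $O_{vw}$. The other $m - 1$ elements lie in the ideal generated by this sequence, so a change of basis replaces them by zero. Thus
  \[
    \operatorname{Ext}_R^j(O_v, O_w) \cong O_{vw} \otimes \Lambda^{j - c_v + m}(\F^{m-1}).
  \]
  The generator $\x_v$ sits in homological degree $0$ of the resolution, and $\delta(\x_v) = -(c_v + |v|)/2$. So $\operatorname{Ext}^j$ consists of maps of drop $j + (|w| - |v| + c_w - c_v)/2$. Substituting $j \geq c_v - m$ and $|w| - |v| = k - 2r$ gives the bound.
\end{proof}

\begin{lem}
  \label{lem:detect}
  Let $g \colon K_v \to K_w$ be a chain map of drop $1$, where $v < w$. Then $g$ is null-homotopic in each of the following cases:
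  \begin{enumerate}
    \item $[v, w]$ is a $1$-face and $\epsilon(g) = 0$;
    \item $[v, w]$ is a toral square and $g$ induces zero on homology;
    \item $[v, w]$ is any other face.
  \end{enumerate}
  The null-homotopy can be chosen to have drop $0$.
\end{lem}

\begin{proof}
  For a split or a toral square, drop $1$ corresponds to $\operatorname{Ext}^0 = \Hom_R(O_v, O_w)$, so $g$ is determined up to homotopy by the map it induces on homology. The functor $\Hom_R(-, R)$ preserves Koszul complexes and exchanges the roles of $\x_v$ and $\one_v$, which reduces the case of a merge to that of a split. Case (3) follows from Lemmas~\ref{lem:kappa} and \ref{lem:ext}. Since the differentials on $K_v$ and $K_w$ are homogeneous, we may replace a null-homotopy by its part of drop $0$.
\end{proof}

\begin{lem}
  \label{lem:filter}
  Every skein cube is homotopy equivalent to a Koszul cube with differential $\sum_{j \geq 1} d^{(j)}$, in which $\epsilon(d_{vw})$ is a unit of $O_{vw}$ for every $1$-face. If the skein cube is $\Z/2$-graded, we may arrange that only odd $j$ occur.
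\end{lem}

\begin{proof}
  By Lemma~\ref{lem:alg}(1), we may assume that the cube is Koszul. We argue by induction on the dimension of a face $[v, w]$ with $v < w$. Suppose that all components on faces of smaller dimension have only positive drops. In the equation
  \begin{equation}
    \label{eq:dsquared}
    d_{ww} d_{vw} + d_{vw} d_{vv} = \sum_{v < u < w} d_{uw} d_{vu},
  \end{equation}
  the right-hand side has drops at least $2$. So $d_{vw}^{(s)}$ is a chain map for each $s \leq 0$. Since $s < \kappa(v, w)$, it is null-homotopic by Lemma~\ref{lem:ext}, and we remove it using Lemma~\ref{lem:alg}(3). This completes the induction.

  Let $f = [v, w]$ be a split. Then $O_w = O_v / (1 + t_C)$ for either new circle $C$, and $d_{vw}$ induces a map $O_v \to O_w$ with cokernel $O_w / (\epsilon(d_{vw}))$. This cokernel is a submodule of the homology of $\cC_f$, which is isomorphic to $O_v$. It is annihilated by $1 + t_C$, which is not a zero divisor on $O_v$. Hence it vanishes, and $\epsilon(d_{vw})$ is a unit. For a merge, apply the same argument to the dual complex.

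  In the $\Z/2$-graded case, all the steps above can be carried out by even maps. On each $K_v$, the grading is $\delta$ modulo $2$, up to a constant that may depend on $v$. Since $\epsilon(d_{vw}) = \epsilon(d_{vw}^{(1)})$ is nonzero on every $1$-face, the constant is the same for all $v$.
\end{proof}

\section{The comparison}
\label{sec:proof}

By Lemma~\ref{lem:filter}, the coefficients $\epsilon$ of a skein cube are monomials. We would like to make all of them equal to $1$ by rescaling the vertices. The next lemma, which uses the planarity of $D$, says that the only obstruction lies on the squares. For a face $f$, let $G_f$ be the quotient of $\Z^E$ by the circles of all resolutions in $f$. For a $1$-face, $G_f$ is the group of units of $O_{vw}$, written additively.

\begin{lem}
  \label{lem:cocycle}
  Suppose we are given $a_{vw} \in G_{[v,w]}$ for each $1$-face, such that
  \[
    a_{vu} + a_{uw} = a_{vu'} + a_{u'w} \in G_f
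  \]
  for each square $f = [v, w]$ with middle vertices $u, u'$. Then there exist $b_v \in \Z^E$ such that $a_{vw} = b_w - b_v$ in $G_{[v,w]}$ for each $1$-face.
\end{lem}

\begin{proof}
  Orient the edges of $D$ as the boundary of the black regions, so that every circle of every resolution is a directed cycle. Regard $\Gamma_f$ as a graph with edge set $E$, with two bivalent vertices at each resolved crossing. The boundary map descends to $\partial \colon G_f \to C_0(\Gamma_f)$. It is injective when $\dim f \leq 1$, since the cycles of $\Gamma_f$ are then spanned by the circles of a single resolution.

  The elements $\partial a_{vw}$ form a $1$-cocycle in the cubical cochain complex $\bigoplus_f C_0(\Gamma_f)$. This complex is a direct sum over the crossings. The summand for a crossing is the tensor product of the cellular cochain complex of $[0,1]^{n-1}$ with a surjection $\Z^2 \oplus \Z^2 \to \Z$, and so it has no cohomology in degree $1$. Hence there are chains $y_v \in C_0(\Gamma_v)$ with
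  \[
    \partial a_{vw} = y_w - y_v \in C_0(\Gamma_{vw}).
  \]
  For a circle $C \subset D_v$, let $\lambda_v(C)$ be the sum of the coefficients of $y_v$ on $C$. It suffices to arrange that all $\lambda_v(C)$ vanish. Indeed, we then have $y_v = \partial b_v$ for some $b_v$, and the claim follows from the injectivity of $\partial$.

  Since $y_w - y_v$ is a boundary in $\Gamma_{vw}$, passing along a $1$-face preserves the value of $\lambda$ on each passive circle, and preserves its sum over the active circles. The boundaries of the black regions form one resolution, and the boundaries of the white regions form another. These circles span $H_1(D)$, which is a direct summand of $\Z^E$. The only relation among them is that the two resolutions have the same sum, and $\lambda$ respects this relation. So there is a homomorphism $\beta \colon \Z^E \to \Z$ that agrees with $\lambda$ on both resolutions. Subtract $\sum_e \beta(e) \operatorname{head}(e)$ from every $y_v$. This does not change the differences $y_w - y_v$, and now $\lambda$ vanishes on these two resolutions.

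  Let $v$ be arbitrary, and let $P$ be a component of $S^2 \setminus D_v$, say a black one. Changing, one at a time, the crossings at which $D_v$ joins black regions, we reach the black resolution. Each change cuts a single black component along an arc. So the sum of $\lambda_v$ over the circles of $\partial P$ equals the sum of $\lambda$ over the boundaries of the black regions in $P$, which is zero. The same holds for white components. The components of $S^2 \setminus D_v$ are the vertices of a tree whose edges are the circles of $D_v$. A function on the edges of a finite tree that sums to zero at every vertex is zero, so $\lambda_v = 0$.
\end{proof}

Theorem~\ref{thm:main} will follow from the next proposition.

\begin{prop}
  \label{prop:rigid}
  Every skein cube for $D$ is homotopy equivalent to a Koszul cube with differential $d^{\cS} + \sum_{j \geq 2} d^{(j)}$. If the skein cube is $\Z/2$-graded, we may arrange that only odd $j$ occur.
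\end{prop}

\begin{proof}
  Let $\cC$ be as in the conclusion of Lemma~\ref{lem:filter}. All further changes of basis will have drop $0$, so they preserve that conclusion.

  \emph{Step 1: The $1$-faces.} For each $1$-face, lift the unit $\epsilon(d_{vw})$ to a monomial $t^{a_{vw}} \in R$. By Lemmas~\ref{lem:sz-coeff}, \ref{lem:detect}(1), and \ref{lem:alg}(3), we may assume that
  \begin{equation}
    \label{eq:edges}
    d_{vw}^{(1)} = t^{a_{vw}} \, d_{vw}^{\cS}.
  \end{equation}
  We check that the $a_{vw}$ satisfy the hypothesis of Lemma~\ref{lem:cocycle}. For a square $f = [v, w]$, write $\nu = t^{a_{vu} + a_{uw}}$ and $\nu' = t^{a_{vu'} + a_{u'w}}$.

  \emph{Step 2: Squares that are not toral.} Let $P = d^{\cS}_{uw} d^{\cS}_{vu}$ and $P' = d^{\cS}_{u'w} d^{\cS}_{vu'}$. Equation~\eqref{eq:dsquared} for $\cS$ shows that $P \simeq P'$. The part of drop $2$ of the same equation for $\cC$ shows that $\nu P \simeq \nu' P'$.

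  When all $t_e$ are set to $1$, the differential on $\Hom_R(K_v, K_w)$ vanishes, and $P$ and $P'$ become the same composite of Khovanov's maps. Khovanov's merges are surjective and his splits are injective. So this composite can vanish only if both paths around the square are a split followed by a merge, that is, only if $f$ is toral. Hence $P$ is not null-homotopic. Its class lies in a free module over the domain $O_{vw}$, by Lemma~\ref{lem:ext}. Therefore $\nu = \nu'$ in $O_{vw}$, and so also in $G_f$.

  \emph{Step 3: Toral squares.} Recall that $\x_v$ has the lowest $\delta$-grading in $K_v$, and likewise at the other vertices. So only $d^{(1)}$ contributes when we evaluate \eqref{eq:zigzag} on $\x_v$. By \eqref{eq:edges} and Lemma~\ref{lem:sz-coeff},
  \begin{equation}
    \label{eq:two-rhos}
    \rho_f(\cS) = \sigma + \frac{p}{1+A} + \frac{q}{1+B}, \qquad
    \rho_f(\cC) = \tau + \frac{\nu p}{1+A} + \frac{\nu' q}{1+B},
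  \end{equation}
  where $\sigma, \tau \in O$ are the coefficients of $\x_w$ in $d^{\cS}_{vw}(\x_v)$ and $d^{(1)}_{vw}(\x_v)$.

  Since $\cC$ is a skein cube, the homology of $\cC_f$ is $O / (1 + AB)$. Localizing, we see that $\rho_f(\cC)$ is nonzero and generates the ideal $(1 + AB)$ of $O'$. The units of $O'$ are products of monomials and powers of $1 + A$ and $1 + B$. By \eqref{eq:two-rhos}, $\rho_f(\cC)$ has poles of order exactly one along $A = 1$ and $B = 1$. Comparing with \eqref{eq:rho}, we conclude that
  \[
    \rho_f(\cC) = \omega \, \rho_f(\cS)
  \]
  for a monomial $\omega \in O$. Now compare the two poles in \eqref{eq:two-rhos}. In the group of monomials of $O$, this gives
  \begin{equation}
    \label{eq:residues}
    \omega \equiv \nu \pmod{\langle A \rangle}, \qquad \omega \equiv \nu' \pmod{\langle B \rangle}.
  \end{equation}
  Both $A$ and $B$ are trivial in $G_f$, so $\nu = \nu'$ in $G_f$.

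  \emph{Step 4: Rescaling.} Apply Lemma~\ref{lem:cocycle}, and rescale each $K_v$ by $t^{b_v}$, so that all the coefficients $\epsilon$ become $1$. Repeating Step~1 with all $a_{vw} = 0$, we may assume that $d^{(1)} = d^{\cS}$ on all $1$-faces.

  For a toral square, \eqref{eq:residues} now says that $\omega \in \langle A \rangle \cap \langle B \rangle$, so $\omega = 1$. By \eqref{eq:two-rhos}, $\tau = \sigma$. Equation~\eqref{eq:dsquared} shows that $d^{(1)}_{vw} + d^{\cS}_{vw}$ is a chain map, and we have just seen that it induces zero on homology. By Lemmas~\ref{lem:detect}(2) and \ref{lem:alg}(3), we may assume that $d^{(1)} = d^{\cS}$ on all toral squares as well.

  \emph{Step 5: The remaining faces.} Let $[v, w]$ be any other face of dimension at least $2$, and assume inductively that $d^{(1)} = d^{\cS}$ on all faces of smaller dimension. By \eqref{eq:dsquared}, $d^{(1)}_{vw} + d^{\cS}_{vw}$ is a chain map of drop $1$. It is null-homotopic by Lemma~\ref{lem:detect}(3), and we remove it using Lemma~\ref{lem:alg}(3). This affects no other face of the same or smaller dimension, and so completes the induction.
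\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By Proposition~\ref{prop:floer}, we may apply Proposition~\ref{prop:rigid} to $\cX$. A homotopy equivalence of cubes over $R$ remains one when all $t_e$ are set to $1$. Under this specialization, $\cX$ becomes $X(D)$ and $d^{\cS}$ becomes $\dsz$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
  Choose a connected diagram of $L$, and filter the complex in Theorem~\ref{thm:main} by $\delta$. The associated graded complex is Szab\'o's.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
  Write the differential in Theorem~\ref{thm:main} as $d_{\mathrm{Kh}} + \Delta$, where $d_{\mathrm{Kh}}$ is Khovanov's differential. Choose a bigraded deformation retraction of the Khovanov complex onto $\Kht(L)$, with inclusion $\iota$, projection $\pi$, and homotopy $H$. Then $H$ lowers the height by $1$ and has drop $-1$. Every term of $H \Delta$ either has positive drop, or has drop $0$ and raises the height. So $H \Delta$ is nilpotent, and the perturbation lemma gives the differential
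  \[
    \sum_{i \geq 0} \pi \Delta (H \Delta)^i \iota
  \]
  on $\Kht(L)$. The resulting homotopy equivalences respect the height filtration, and the homotopies lower the height by at most $1$. Therefore, this differential determines the Ozsv\'ath--Szab\'o spectral sequence from the $E^2$ page on.

  Any term that involves some $d^{(j)}$ with $j \geq 3$ has drop at least $3$, and so vanishes by our hypothesis on $\Kht(L)$. The remaining terms are exactly those that the same construction produces from $\dsz$. Hence the two spectral sequences agree. Finally, the reduced Khovanov homology of a link of Turaev genus $g$ is supported in $g + 1$ consecutive $\delta$-gradings \cite{CKS}.
\end{proof}

\section{The spanning tree complex}
\label{sec:tree}

To prove Theorem~\ref{thm:tree}, we must show that the weights in its statement do not change the homology of $\cS$. The corresponding fact for $\cX$ has a homological explanation, and Lemma~\ref{lem:ext} lets us transfer it.

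Fix a crossing $c$, whose upper strand consists of the edges $e$ and $e'$. Let $R_z = R[z^{\pm 1}]$. For a cube $\cC$ over $R$, let $\cC_1 = \cC \otimes_R R_z$, and let $\cC_z$ be obtained from $\cC_1$ by substituting $z t_e$ for $t_e$ and $z^{-1} t_{e'}$ for $t_{e'}$ in the differential.

\begin{lem}
  \label{lem:gauge}
  $\cS_1$ and $\cS_z$ are homotopy equivalent as $\delta$-graded complexes over $R_z$.
\end{lem}

\begin{proof}
  When $c$ is unresolved, the meridians $\mu_e$ and $\mu_{e'}$ are homotopic along the upper strand, away from the other crossings. So $\gamma_e - \gamma_{e'}$ is null-homologous in the $\infty$-filling of $M$ at $c$. On the Heegaard surface, it is therefore the sum of a boundary $\partial Q$, of push-offs of $\boldsymbol{\alpha}$-curves, and of push-offs of curves common to all $\boldsymbol{\eta}(v)$ with $v_c = \infty$.

  Let $\psi$ be a polygon counted in $\cX^c$. Push-offs of the first kind miss $\partial_{\boldsymbol{\alpha}} \psi$. Those of the second kind miss the rest of $\partial \psi$, and so they too have zero intersection number with $\partial_{\boldsymbol{\alpha}} \psi$. The number $\partial_{\boldsymbol{\alpha}} \psi \cdot \partial Q$ is the difference of the total multiplicities of $Q$ at the two generators that $\psi$ connects. Hence rescaling generators by powers of $z$ gives an isomorphism $\cX^c_1 \cong \cX^c_z$.

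  Let $\cC$ be the Koszul cube obtained from $\cX$ in Proposition~\ref{prop:rigid}. By Proposition~\ref{prop:floer}, $\cC_1$ and $\cC_z$ are homotopy equivalent as cubes in the directions other than $c$. In other words, the maps and homotopies have components from $v$ to $w$ only when $v_i \leq w_i$ for all $i \neq c$. For such a pair we have $r \leq 1$, and so $\kappa(v, w) - r \geq 0$ by Lemma~\ref{lem:kappa}.

  The vanishing in Lemma~\ref{lem:ext} still holds if we make the substitution in either or both of $K_v$ and $K_w$. Indeed, the monomials of the non-root circles of $D_v$ and of the unpointed circles of $D_w$ remain part of a system of coordinates for $R_z$, so we still have a regular sequence of length $c_v - m$. Now consider the complex of all maps of the above kind between any two of $\cS_1$ and $\cS_z$. Filtering it by $|w| - |v|$, we see that it has no homology in negative drops.

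  Suppose a chain map between $\cC_1$ and $\cC_z$ has a lowest part of negative drop. That part is a chain map for $d^{\cS}$, and so it can be removed by a homotopy. Repeating this, we may assume that both homotopy equivalences have only drops $\geq 0$. Likewise, if a homotopy from one of their composites to the identity has a lowest part of drop $\leq -2$, then that part is a chain map for $d^{\cS}$, and can be removed by adding a boundary. The parts of drop $0$ of the two equivalences, with the parts of drop $-1$ of the two homotopies, now form a graded homotopy equivalence between $\cS_1$ and $\cS_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
  Apply Lemma~\ref{lem:gauge} at each crossing $c$ in turn, with $z = z_c$. Then set all $t_e$ to $1$, and extend scalars to $\KK$. We find that $\Szt(L) \otimes \KK$ is the homology of the specialization of $\cS$ in which $t_e$ is the weight of $e$ defined in Section~\ref{sec:intro}.

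  Let $C$ be a circle of a disconnected resolution $D_v$. Since $D$ is connected, $C$ is adjacent to a different circle at some crossing $c$. It then contains exactly one of the two upper edges at $c$, so $z_c$ appears in $t_C$ with exponent $\pm 1$. Thus $K_v$ becomes contractible. For a connected resolution, $K_v$ has rank $1$.

  Canceling the contractible vertices leaves a differential of drop $1$ on $T(D)$, with components only from $v$ to $w \geq v$. By the grading, such a component has $|w| = |v| + 2$. A square whose initial and terminal resolutions are connected is toral, and the component is the map \eqref{eq:zigzag}. By Lemma~\ref{lem:sz-coeff}, it is given by \eqref{eq:tree}.

  Finally, suppose that ``upper'' and ``lower'' had to be exchanged in Lemma~\ref{lem:sz-coeff}. Then we apply the argument to the diagram obtained by viewing $D$ from the other side of the projection sphere. This diagram represents the same link and has the same resolutions, with upper and lower strands exchanged. Since $\Szt(L)$ is a link invariant, we obtain the theorem as stated.
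\end{proof}

\end{document}
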